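\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheoremstyle{para}{}{}{\normalfont}{}{\bfseries}{}{5pt}{(\thmnumber{#2})}
\theoremstyle{para}
\newtheorem{para}[equation]{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\id}{\mathrm{id}}

\title{The Automorphisms of the Skeleton of a Torus}
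\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The volume preserving birational maps of an $n$-dimensional torus act on its essential skeleton $\R^n$ by integral piecewise linear automorphisms. For $n=2$ it is known that every such automorphism arises in this way. We prove the same for $n=3$ and $n=4$. More precisely, in these dimensions the group of integral piecewise linear automorphisms of $\R^n$ is generated by $\GL_n(\Z)$ and a single mutation.

For $n=5$ we determine the obstruction to such a factorization. The mutations generate a normal subgroup of the orientation preserving automorphisms, and the quotient is the smooth mapping class group of the $4$-sphere.

As an application, every isomorphism between the dual complexes of two log rational Calabi--Yau pairs of dimension at most four is induced by a volume preserving birational map.
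\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero, and let $T$ be the torus over $k$ with coordinates $z_1,\ldots,z_n$ and volume form $\Omega=d\log z_1\wedge\cdots\wedge d\log z_n$. We denote by $\Bir(T,\Omega)$ the group of birational maps $F$ of $T$ such that $F^*\Omega=\pm\Omega$. The monomial valuations of $k(T)$ form a copy of $\R^n$, the essential skeleton of $T$. This space depends only on the function field and on $\Omega$, so $\Bir(T,\Omega)$ acts on it. We obtain a homomorphism
$$\trop\colon\Bir(T,\Omega)\longrightarrow\Gamma_n,$$
where $\Gamma_n$ is the group of homeomorphisms of $\R^n$ that agree with an element of $\GL_n(\Z)$ on each cone of some complete rational fan.

The simplest non-linear element of $\Gamma_n$, for $n\geqslant2$, is the \emph{mutation}
$$\mu(x_1,\ldots,x_n)=(x_1,\ldots,x_{n-1},\,x_n+\max(0,x_1)).$$
It is the image of the map $z_n\mapsto z_nz_1/(1+z_1)$. Let $E_n$ be the subgroup of $\Gamma_n$ generated by $\GL_n(\Z)$ and $\mu$.

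This paper is concerned with two questions. Is $\trop$ surjective? Is $\Gamma_n$ finitely generated? Both have a positive answer if $\Gamma_n=E_n$.

\subsection{The action on the skeleton.}
Kontsevich and Soibelman \cite{KS} introduced the skeleton of a volume form, and observed that automorphisms act on it by piecewise linear maps. Its birational invariance is developed in \cite{MN}, for pairs in \cite{BM}, and over trivially valued fields in \cite{MMS}.

The case of a two-dimensional torus is well understood. Usnich \cite{Usn} shows that the orientation preserving subgroup of $\Gamma_2$ is Thompson's circle group, and that it is generated by $\SL_2(\Z)$ and $\mu$. Blanc \cite{Bla} proves that the birational group itself is generated by translations, monomial maps and one mutation. In higher dimension the birational group is more complicated: Loginov and Zhang \cite{LZ} show that over $\mathbb C$ it is not generated by pseudo-regularizable maps when $n\geqslant4$.

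\subsection{Piecewise integral projective maps.}
Through its action on rays, $\Gamma_n$ is the group of piecewise integral projective homeomorphisms of $S^{n-1}$. Such groups were introduced by Thurston as higher-dimensional versions of Thompson's groups, see \cite[\S7]{CFP}. Their elements are abundant, because every combinatorial isomorphism between two unimodular fans defines one. By the theorem of Morelli and W{\l}odarczyk \cite{Mor,Wlo} the two fans are joined by blow-ups and blow-downs, but this does not factor the isomorphism. We know of no answer in the literature to either question for $n\geqslant3$.

\subsection{Main results.}
We answer both questions in dimensions three and four.

\begin{theorem}\label{thm main}
For $n\leqslant4$, the group $\Gamma_n$ is generated by $\GL_n(\Z)$ and the mutation $\mu$. In particular $\Gamma_n$ is finitely generated, and $\trop\colon\Bir(T,\Omega)\to\Gamma_n$ is surjective.
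\end{theorem}

The bound on $n$ has a topological origin. A superscript $+$ denotes the subgroup that preserves orientation.

\begin{theorem}\label{thm five}
For $2\leqslant n\leqslant5$ there is an exact sequence of groups
$$1\longrightarrow E_n^+\longrightarrow\Gamma_n^+\longrightarrow\pi_0\Diff^+(S^{n-1})\longrightarrow1.$$
In particular, $\Gamma_5=E_5$ if and only if every orientation preserving diffeomorphism of $S^4$ is smoothly isotopic to the identity.
\end{theorem}

The group on the right is trivial for $n\leqslant4$, by theorems of Smale and Cerf. Its determination for $n=5$ is a well-known problem of four-dimensional topology, on which we make no claim. Thus we do not decide the two questions for $n\geqslant5$. We do show that $\Gamma_n=E_n$ for any single $n\geqslant5$ would force $\pi_0\Diff^+(S^4)$ to be trivial (Corollary \ref{cor higher}).

\subsection{Application to dual complexes.}
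A \emph{log rational Calabi--Yau pair} is a smooth projective variety $X$ with an snc anticanonical divisor $D$, such that some birational map $X\dashrightarrow T$ pulls $\Omega$ back to a form with divisor $-D$.

\begin{cor}\label{cor dual}
Assume that $k$ is algebraically closed. Let $(X,D)$ and $(X',D')$ be log rational Calabi--Yau pairs of dimension at most four whose dual complexes are simplicial. For every isomorphism between the dual complexes, there is a volume preserving birational map $X\dashrightarrow X'$ that sends each component of $D$ birationally onto the corresponding component of $D'$.
\end{cor}

\subsection{Linear isotopies.}
The group $\Gamma_n$ is discrete, but its elements can be deformed among piecewise linear maps with real coefficients. The main point of the proof is that the class of an element modulo $E_n^+$ is unchanged by such a deformation. To see this we attach to every real simplicial polytope an integral parametrization of the cone over its boundary, well defined modulo $E_n^+$.

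Several of our tools are classical. The use of elements of small support follows Epstein \cite{Eps}. That a moving polytope changes by bistellar moves goes back to Ewald \cite{Ewa}. The cycles of moves that we meet are faces of secondary polytopes \cite{GKZ}, and similar cycles appear in Gaifullin's work on Pontryagin classes \cite{Gai}. The relation between linear isotopies and diffeomorphisms of spheres goes back to Kuiper \cite{Kui}, and our proof of the version we need follows the smoothing method of Munkres \cite{Mun}; see also \cite{Lan}. What is new is the comparison of linear isotopies with mutations.

\subsection{Structure of the paper.}
In section \ref{sec mutations} we show that $E_n^+$ is normal in $\Gamma_n$ whenever $\Gamma_{n-1}=E_{n-1}$. Section \ref{sec moves} realizes bistellar moves by integral maps and establishes their relations modulo $E_n^+$. In section \ref{sec polytopes} we use these relations to identify $\Gamma_n^+/E_n^+$ with the set of linear isotopy classes. Section \ref{sec smoothing}, which is independent of the previous ones, computes this set for $n\leqslant5$. The main theorems and the applications are proved in section \ref{sec proofs}.

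\subsection{Notation.}
\begin{para}
All fans are finite and complete. We identify a simplicial fan with its simplicial complex, and a rational ray with its primitive generator. A fan is \emph{unimodular} if its maximal cones are spanned by bases of $\Z^n$. It is \emph{projective} if it carries a strictly convex function that is linear on each cone. Equivalently, it is the fan over the faces of a polytope. The star $\St(u)$ of a ray $u$ is the union of the closed cones that contain it.

Stellar subdivisions of a fan are taken at a vector in the relative interior of a cone of dimension at least two. They preserve projectivity. A \emph{blow-up} of a unimodular fan is the stellar subdivision at the sum of the generators of a cone.

A function on $\R^n$ is \emph{integral PL} if it is continuous, and linear with integer coefficients on each cone of a rational fan. A homeomorphism is \emph{supported} in a closed set if it is the identity outside that set. We put $E_1=\Gamma_1=\{\pm1\}$.
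\end{para}

\begin{para}\label{par toric}
We use three results on fans.
\begin{enumerate}
\item A unimodular fan can be made to refine any given rational fan by finitely many blow-ups of two-dimensional cones \cite{DP}.
\item Two projective unimodular fans in $\R^n$ are joined by a sequence of blow-ups and their inverses, through projective unimodular fans (\cite{Mor,Wlo}; see \cite[\S2.7]{AKMW} for projectivity).
\item A rational simplicial fan becomes unimodular after finitely many stellar subdivisions \cite[\S11.1]{CLS}.
\end{enumerate}
\end{para}

\section{The group generated by mutations}\label{sec mutations}

\subsection{Tropicalization.}
\begin{para}\label{par trop}
For $x\in\R^n$, let $v_x$ be the monomial valuation with $v_x(z_i)=x_i$. For $F\in\Bir(T,\Omega)$ we set
$$\trop(F)(x)=\big(v_x(F^*z_1),\ldots,v_x(F^*z_n)\big).$$
The coordinates of this map are integral PL functions. The divisors over $T$ along which $\Omega$ has a pole are the log canonical places of a smooth toric compactification. They are therefore exactly the $v_x$ with $x$ primitive. Hence $v_x\circ F^*=v_{\trop(F)(x)}$ for primitive $x$. It follows that $\trop(F\circ F')=\trop(F)\circ\trop(F')$ on $\Z^n$, and then on $\R^n$ by homogeneity and continuity. Thus $\trop$ is a homomorphism to $\Gamma_n$. Its image contains $E_n$, since $\GL_n(\Z)$ is the image of the monomial maps.
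\end{para}

\subsection{Shears.}
\begin{para}\label{par star}
A \emph{shear} is a map $x\mapsto x+f(x)v$, where $v\in\Z^n$ and $f$ is an integral PL function invariant under translation by $\R v$.

Let $u$ be a ray of a unimodular fan, and choose integral coordinates $(x_1,x')$ with $u=e_1$. The link of $u$ projects bijectively onto a unimodular fan in $\R^{n-1}$. So it is the graph of an integral PL function $g$, and
$$\St(u)=\{x_1\geqslant g(x')\}.$$
The function $\theta_u=\max(0,x_1-g(x'))$ is linear on each cone, equals $1$ at $u$, and vanishes on the other rays.
\end{para}

\begin{lemma}\label{lem shears}
The group $E_n^+$ is generated by the shears.
\end{lemma}
\begin{proof}
We show by induction on $n$ that all shears lie in $E_n$. The case $n=1$ is trivial. For $n\geqslant2$ we may assume $v=e_n$. Let $M$ be the set of integral PL functions $f$ on $\R^{n-1}$ whose shear lies in $E_n$. It is an additive group and contains $\max(0,x_1)$. It is stable under precomposition with $E_{n-1}$, because $E_{n-1}\times\id\subseteq E_n$. By induction $E_{n-1}$ contains the shears of $\R^{n-1}$, so $M$ contains all the functions $\theta_u$ of (\ref{par star}). Every integral PL function is linear on the cones of a unimodular fan, and is then equal to $\sum_uf(u)\theta_u$. So $M$ contains all of them.

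The subgroup generated by the shears is normalized by $\GL_n(\Z)$, and contains $\mu$ and $\SL_n(\Z)$. Hence it has index two in $E_n$ and equals $E_n^+$.
\end{proof}

\begin{lemma}\label{lem germ}
Assume that $\Gamma_{n-1}=E_{n-1}$. Let $\phi\in\Gamma_n$ be linear on the cones of a unimodular fan, and let $u$ be a ray of this fan. Then $\phi$ agrees on $\St(u)$ with an element of $E_n$.
\end{lemma}
\begin{proof}
After composing with linear maps we have $u=\phi(u)=e_1$. On $\St(u)$ the map then has the form $(x_1,x')\mapsto(x_1+h(x'),\bar\phi(x'))$, with $h$ integral PL and $\bar\phi\in\Gamma_{n-1}=E_{n-1}$. This formula defines an element of $E_n$.
\end{proof}

\subsection{Normality.}
\begin{para}\label{par slide}
Let $u$ and $w$ span a two-dimensional cone of a unimodular fan, and let $L\subset\R^n$ be the union of the cones in its link. We write
$$C(u',w')=\R_{\geqslant0}u'+\R_{\geqslant0}w'+L.$$
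We construct an element $s_{u,w}\in E_n^+$, supported in $\St(u)$, that maps $C(u,w)$ onto $C(u+w,w)$.

Choose coordinates $(x_1,x_2,x'')$ with $u=e_1$ and $w=e_2$. By (\ref{par star}), we have $\St(u)=\{x_1\geqslant g(x_2,x'')\}$, and the star of $w$ in the quotient fan in $\R^n/\R u$ is $\{x_2\geqslant g'(x'')\}$. The map
$$\kappa(x)=\big(x_1-g(x_2,x''),\ x_2-g'(x''),\ x''\big)$$
is a product of two shears. It sends $\St(u)$ onto $\{x_1\geqslant0\}$. It sends $su+tw+\ell$ to $(s,t,\ell'')$ for $s,t\geqslant0$ and $\ell\in L$. We take $s_{u,w}=\kappa^{-1}\circ\nu\circ\kappa$, where $\nu$ is the shear $x\mapsto x+\max(0,x_1)e_2$.
\end{para}

\begin{prop}\label{prop normal}
If $\Gamma_{n-1}=E_{n-1}$, then $E_n^+$ is normal in $\Gamma_n$.
\end{prop}
\begin{proof}
For a unimodular fan $\Sigma$, let $H(\Sigma)$ be the group generated by the elements of $E_n^+$ that are supported in the star of some ray of $\Sigma$. If $\Sigma_0$ is the fan of coordinate orthants, then $H(\Sigma_0)$ contains the maps $x\mapsto x\pm\max(0,\pm x_i)e_j$ for $i\neq j$. So it contains $\SL_n(\Z)$, the map $\mu$, and the conjugates of $\mu$ by coordinate reflections. Therefore $H(\Sigma_0)=E_n^+$.

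Let $\Sigma'$ be the blow-up of $\Sigma$ at a two-dimensional cone with generators $a,b$. Put $c=a+b$, and write $\St'$ for stars in $\Sigma'$. We claim that $H(\Sigma)\subseteq H(\Sigma')$. Among the rays of $\Sigma$, only $a$ and $b$ have a different star in $\Sigma'$, so by symmetry it suffices to consider $a$. The cones $\{a,c\}$ and $\{c,b\}$ have the same link, and
$$\St(a)=\St'(a)\cup C(c,b),\qquad \St'(c)=C(a,c)\cup C(c,b).$$
We apply (\ref{par slide}) to $\Sigma'$. The map $s_{b,c}$ is the identity on $\St'(a)$, so it sends $\St(a)$ onto $\St'(a)\cup C(c,b+c)$. The map $s_{c,b}$ is supported in $\St'(c)$ and sends $C(c,b)$ onto $C(b+c,b)$. It therefore sends $C(a,c)$ onto $C(a,c)\cup C(c,b+c)$, and $\St'(a)$ onto $\St'(a)\cup C(c,b+c)$. Thus the element $s_{c,b}^{-1}s_{b,c}$ of $H(\Sigma')$ maps $\St(a)$ onto $\St'(a)$. It conjugates every element of $E_n^+$ supported in $\St(a)$ into $H(\Sigma')$, which proves the claim.

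Now let $\phi\in\Gamma_n$. By (\ref{par toric})(1), it is linear on a fan $\Sigma$ obtained from $\Sigma_0$ by such blow-ups, and $H(\Sigma)=E_n^+$ by the claim. Let $g\in E_n^+$ be supported in the star of a ray of $\Sigma$. By Lemma \ref{lem germ}, $\phi$ agrees on this star with some $e\in E_n$. Hence $\phi g\phi^{-1}=ege^{-1}\in E_n^+$.
\end{proof}

\section{Bistellar moves and integral structures}\label{sec moves}

In this section and the next we fix $n\geqslant2$, and we assume that
\begin{equation*}
\Gamma_j=E_j\quad\text{for all }j<n.\tag{H}
\end{equation*}
Spheres and balls are finite simplicial complexes that are PL homeomorphic to a standard sphere or ball. Unless stated otherwise, they have dimension $n-1$.

\subsection{The cone over a simplicial complex.}
\begin{para}
Let $K$ be a simplicial complex with vertices in a finite set $I$. We denote by $|K|\subset\R^I_{\geqslant0}$ the set of vectors whose support is a face of $K$. An \emph{integral isomorphism} between such cones is a homeomorphism which, together with its inverse, has integral PL coordinates. A unimodular fan $\Sigma$ comes with an integral isomorphism $r_\Sigma\colon|\Sigma|\to\R^n$, sending each basis vector to the corresponding ray generator.

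We write $\sigma\tau$ for the union of disjoint subsets of $I$. For non-empty $\sigma$ we set
$$e_\sigma=\sum_{i\in\sigma}e_i,\qquad x_\sigma=\min_{i\in\sigma}x_i.$$
Joins correspond to products: $|K*L|=|K|\times|L|$. Moreover, the projection identifies $|\partial\sigma|$ with $\R^\sigma/\R e_\sigma$.
\end{para}

\begin{para}
Suppose that the star of a non-empty face $\sigma$ of $K$ is $\sigma*\partial\tau*L$, and that $\tau$ is not a face of $K$. The \emph{move} $(\sigma|\tau)$ replaces this star by $\partial\sigma*\tau*L$. If $K'$ is the resulting complex, then
\begin{equation}\label{equ move}
\beta_{\sigma|\tau}(x)=x+x_\sigma\,(e_\tau-e_\sigma)
\end{equation}
is an integral isomorphism $|K|\to|K'|$, with inverse $\beta_{\tau|\sigma}$. It is the identity outside the open star of $\sigma$.

When $\tau$ is a single new vertex $z$, the move is a stellar subdivision. If $\Sigma'$ is the blow-up of a unimodular fan $\Sigma$ at $\sigma$, then
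\begin{equation}\label{equ blowup}
r_{\Sigma'}\circ\beta_{\sigma|z}=r_\Sigma.
\end{equation}
\end{para}

\begin{lemma}\label{lem extension}
If a ball $B$ is a subcomplex of two spheres $K_1$ and $K_2$, then the identity of $|B|$ extends to an integral isomorphism $|K_1|\to|K_2|$.
\end{lemma}
\begin{proof}
We use two theorems of Newman and Alexander. The closure of the complement of a ball in a sphere of the same dimension is a ball \cite[Corollary 3.13]{RS}. Every ball can be turned into the cone on its boundary by stellar subdivisions at interior faces and their inverses \cite[\S\S3--4]{Lic}. By (\ref{equ move}), both complements are therefore integrally isomorphic to the cone on $\partial B$, by maps that fix $|\partial B|$.
\end{proof}

\begin{para}\label{par tame}
Taking for $B$ a single simplex, we see that $|K|$ is integrally isomorphic to $\R^n$ for every sphere $K$. We call an integral automorphism of $|K|$ \emph{tame} if it corresponds to an element of $E_n^+$. By Proposition \ref{prop normal}, this does not depend on the isomorphism with $\R^n$. For two integral isomorphisms $g,g'$ with the same source and target, we write $g\equiv g'$ if $g^{-1}g'$ is tame. This relation is compatible with composition.

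We use the same language for isomorphisms of balls that fix the boundary pointwise, by extending them by the identity to a sphere. By Lemma \ref{lem extension}, the choice of this sphere is irrelevant.
\end{para}

\subsection{Splitting a move.}

\begin{lemma}\label{lem split}
Let $B=\sigma*\partial\tau*\partial\alpha$ be a ball, where $\alpha=\alpha'\alpha''$ and the sets $\sigma,\tau,\alpha',\alpha''$ are non-empty. Then $(\sigma\alpha''|\tau)$ followed by $(\sigma|\tau\alpha')$ has the same effect on $B$ as $(\sigma|\tau)$, and
$$\beta_{\sigma|\tau\alpha'}\circ\beta_{\sigma\alpha''|\tau}\equiv\beta_{\sigma|\tau}.$$
\end{lemma}
\begin{proof}
The link of $\sigma\alpha''$ in $B$ is $\partial\tau*\partial\alpha'$. After the first move, the link of $\sigma$ is $\partial(\tau\alpha')*\partial\alpha''$. So both moves are defined, and they lead to $\partial\sigma*\tau*\partial\alpha$. By (\ref{equ move}), the composite map is
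$$x\longmapsto x+x_\sigma(e_\tau-e_\sigma)+x_\sigma e_{\alpha'}-x_{\sigma\alpha''}\,e_\alpha.$$
Write $|B|=|\sigma*\partial\tau|\times(\R^\alpha/\R e_\alpha)$. Then the composite is $\beta_{\sigma|\tau}\circ h$, where
$$h(y,t)=(y,\ t+y_\sigma e_{\alpha'}).$$
Now $B$ is the star of $\sigma$ in the sphere $\partial(\sigma\tau)*\partial\alpha$. The cone over this sphere is a product of two vector spaces, and the extension of $h$ by the identity is given by the same formula. It is a shear, so $h$ is tame.
\end{proof}

\subsection{The cycle of moves of a Gale diagram.}
\begin{para}\label{par gale}
Let $I$ have $n+2$ elements, and let $w=(w_i)_{i\in I}$ be non-zero vectors that positively span $\R^2$. For $\xi\in\R^2$ on none of the rays $\R_{\geqslant0}w_i$, let $S_w(\xi)$ be the complex whose maximal faces are the sets $I\setminus\{i,j\}$ such that $\xi$ lies in the cone spanned by $w_i$ and $w_j$. By Gale duality \cite[Chapter 5]{DRS}, these complexes are the regular triangulations of the configuration of $n+2$ points in $\R^{n-1}$ with Gale diagram $w$. In particular they are balls.

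Suppose that no two of the $w_i$ point in opposite directions, and let $\xi$ turn counterclockwise across one of the rays. Let $\alpha$ be the set of indices on that ray, and let $\sigma$ and $\tau$ be the sets of indices to its left and to its right. The omitted pairs $\{i,j\}$ with $i\in\alpha$ and $j\in\tau$ are replaced by those with $i\in\alpha$ and $j\in\sigma$. So $S_w(\xi)$ changes by the move $(\sigma|\tau)$ on the star $\sigma*\partial\tau*\partial\alpha$.

Composing the maps (\ref{equ move}) along a full turn gives an automorphism $\gamma(w)$ of $|S_w(\xi)|$ that fixes the boundary. Its tameness does not depend on the starting point.
\end{para}

\begin{prop}\label{prop gale}
If the $w_i$ are pairwise linearly independent, then $\gamma(w)$ is tame.
\end{prop}
\begin{proof}
\emph{Step 1: diagrams with three rays.} Suppose that the vectors lie on three rays, with index sets $\alpha_1,\alpha_2,\alpha_3$, and start from the complex $\alpha_1*\partial\alpha_2*\partial\alpha_3$. By (\ref{equ move}), we have $\gamma(w)(x)-x=\sum c_ie_{\alpha_i}$ with $\sum c_i=0$. Both $x$ and its image have minimum zero on $\alpha_2$ and on $\alpha_3$. So all $c_i$ vanish and $\gamma(w)=\id$.

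\emph{Step 2: separating vectors on a ray.} Suppose that a ray carries the index set $\alpha'\alpha''$, and turn the vectors indexed by $\alpha''$ slightly counterclockwise. The move $(\sigma|\tau)$ at this ray is replaced by $(\sigma\alpha''|\tau)$ followed by $(\sigma|\tau\alpha')$. The other moves do not change. By Lemma \ref{lem split}, the tameness of $\gamma(w)$ is unaffected.

\emph{Step 3: passing through an opposite pair.} Suppose that $w_a=(1,0)$ and $w_b=(-1,0)$, and that all other pairs are independent. Let $\sigma$ and $\tau$ index the vectors in the open upper and lower half-planes. Both sets are non-empty. Let $w^+$ and $w^-$ be obtained by moving $w_b$ slightly up and slightly down. We show that $\gamma(w^+)$ is tame if and only if $\gamma(w^-)$ is tame.

The moves at the rays other than $a$ and $b$ are the same for $w$, $w^+$ and $w^-$. They take place inside $S_w(\xi)$ and fix its boundary. The remaining data are as follows, for $\xi$ away from the horizontal axis.
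$$\begin{array}{c|c|c|c|c}
&\text{move at }a&\xi\text{ above}&\text{move at }b&\xi\text{ below}\\ \hline
w^+&(\sigma b|\tau)&S_w(\xi)\cup\sigma\tau&(\tau|\sigma a)&S_w(\xi)\\
w^-&(\sigma|\tau b)&S_w(\xi)&(\tau a|\sigma)&S_w(\xi)\cup\sigma\tau
\end{array}$$

The polytope with Gale diagram $w$ has a facet spanned by $\sigma\tau$. The complex $S_w(\xi)$ triangulates it as $\sigma*\partial\tau$ for $\xi$ below the axis, and as $\partial\sigma*\tau$ for $\xi$ above. Attach to $S_w(\xi)$ the cone over this triangulated facet, with a new vertex $c$. The enlarged balls are related by the move $(\sigma|\tau)$ on $\sigma*\partial\tau*\partial(bc)$ at the ray $a$, and by the move $(\tau|\sigma)$ on $\tau*\partial\sigma*\partial(ac)$ at the ray $b$. Let $\gamma'$ be the automorphism given by a full turn.

By Lemma \ref{lem split}, up to $\equiv$ we may replace the move at $a$ by $(\sigma b|\tau)$ followed by $(\sigma|\tau c)$, and the move at $b$ by $(\tau c|\sigma)$ followed by $(\tau|\sigma a)$. The two moves that involve $c$ are the identity on $|S_w(\xi)|$ for $\xi$ above the axis. They commute with the moves between them, and so they cancel. What remains is $\gamma(w^+)$, extended by the identity.

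We may instead use $(\sigma c|\tau)$ followed by $(\sigma|\tau b)$ at $a$, and $(\tau a|\sigma)$ followed by $(\tau|\sigma c)$ at $b$. Now the moves that involve $c$ cancel across the lower half-plane, and what remains is $\gamma(w^-)$. Hence each of $\gamma(w^\pm)$ is tame if and only if $\gamma'$ is.

\emph{Step 4: conclusion.} By Carath\'eodory's theorem, three of the $w_i$ positively span $\R^2$. Keep them fixed, and rotate the other vectors one at a time into general position in a small angle around the first of the three. A moving vector crosses the rays of the others, or their opposites, one at a time. By Steps 2 and 3 this does not affect tameness. By Step 2 we can then merge the vectors in the small angle into one ray, and Step 1 applies.
\end{proof}

\section{The class of a simplicial polytope}\label{sec polytopes}

\subsection{Construction of the class.}
\begin{para}
Let $N\geqslant n+3$, and let $X\subset(\R^n)^N$ be the space of configurations $p=(p_1,\ldots,p_N)$ that affinely span $\R^n$. Its complement has codimension at least three, so $X$ is connected and simply connected.

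A \emph{facet} of $p$ is the set of indices of the points that lie on a facet of the convex hull. It is \emph{degenerate} if it has more than $n$ elements. A \emph{circuit} is a minimal affinely dependent set. The signs of its affine relation divide it into two parts.

Let $X_0$ be the open set where no facet is degenerate. On $X_0$ the facets form a locally constant sphere $K(p)$. Let $X_1$ be the smooth hypersurface where exactly one facet is degenerate and this facet is a circuit $\sigma\tau$. Crossing $X_1$ changes $K(p)$ by the move $(\sigma|\tau)$ or its inverse. Thus a generic path between $p,p'\in X_0$ defines an integral isomorphism $|K(p)|\to|K(p')|$, which we call its \emph{transport}.
\end{para}

\begin{lemma}\label{lem strata}
Outside a semialgebraic set of codimension at least three, every point of $X\setminus(X_0\cup X_1)$ is of one of the following types.
\begin{enumerate}
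\item[(a)] There are exactly two degenerate facets, and both are circuits.
\item[(b)] A circuit $\sigma\tau$ with $n$ elements spans a face of codimension two. The degenerate facets are the two facets $\sigma\tau a$ and $\sigma\tau b$ that contain it.
\item[(c)] There is exactly one degenerate facet. It consists of $n+2$ points, any $n$ of which are affinely independent.
\end{enumerate}
\end{lemma}
\begin{proof}
The locus where $n$ given points are affinely dependent is irreducible of codimension two. At its general point they form a circuit, and every dependent set of $n+1$ points contains this circuit. A degenerate facet is then a pyramid over the circuit, and we get type (b). Similarly, the locus where $n+2$ given points lie in a hyperplane is irreducible of codimension two, and its general point is in $X_0$ or of type (c).

Away from these loci, every degenerate facet is a circuit of $n+1$ points, and imposes the vanishing of one determinant. Consider at most three such facets. The normals of at most three facets of a polytope through a common point are linearly independent. So we can move a point of one circuit off its hyperplane while keeping it on the other hyperplanes that contain it. The determinants therefore have independent differentials, and three degenerate facets occur only in codimension three.
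\end{proof}

\begin{prop}\label{prop transport}
The transport along a generic loop in $X$ is tame.
\end{prop}
\begin{proof}
Contract the loop by a disc in general position. This reduces the statement to small loops around the three strata of Lemma \ref{lem strata}.

In type (a), two walls cross transversally. The two moves take place in different facets, so they commute.

In type (b), the $n+2$ points indexed by $\sigma\tau ab$ satisfy a unique affine relation up to scale. We normalize it to be positive on $\sigma$ and negative on $\tau$. The coefficients of $a$ and $b$ are coordinates transverse to the stratum. When both are positive, the two facets are triangulated as $\sigma*\partial\tau*\partial(ab)$. When both are negative, they are triangulated as $\partial\sigma*\tau*\partial(ab)$. One route between these quadrants gives $(\sigma a|\tau)$ followed by $(\sigma|\tau b)$, and the other gives $(\sigma b|\tau)$ followed by $(\sigma|\tau a)$. By Lemma \ref{lem split}, both transports are $\equiv\beta_{\sigma|\tau}$.

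In type (c), the heights of the $n+2$ points above their hyperplane, modulo affine functions, are coordinates transverse to the stratum. A small loop runs through the regular triangulations of the facet. Its transport is the map $\gamma(w)$ of (\ref{par gale}), which is tame by Proposition \ref{prop gale}.
\end{proof}

\begin{para}\label{par class}
Let $p^0=(e_1,\ldots,e_n,-\sum e_i,0,\ldots,0)$. The complex $K(p^0)$ is that of the fan $\Sigma_{\mathbb P}$ of projective space. For $p\in X_0$, compose the transport from $p$ to $p^0$ with $r_{\Sigma_{\mathbb P}}$. By Proposition \ref{prop transport}, we obtain a well-defined $\equiv$-class $\ft(p)$ of integral isomorphisms $|K(p)|\to\R^n$.

This class does not depend on the numbering of the points. Indeed, transposing two indices $i,j$ gives a second assignment of classes that is compatible with transport. The two assignments agree at a configuration where $p_i=p_j$ is an interior point, so they agree everywhere. The class is also unchanged when interior points are moved, or when the barycenter is added as a new point.

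Hence every simplicial polytope has a class $\ft$, which is locally constant as its vertices move. The polytopes that define a given projective simplicial fan $\Sigma$ form a connected family. So we obtain a class $\ft(\Sigma)$ of integral isomorphisms $|\Sigma|\to\R^n$, invariant under small displacements of the rays. We stress that $\Sigma$ need not be rational.
\end{para}

\subsection{Stellar subdivisions.}

\begin{prop}\label{prop stellar}
Let $\Sigma$ be a projective simplicial fan, and let $\Sigma'$ be a stellar subdivision at a cone $\sigma$, with new ray $z$. Then $\ft(\Sigma')\circ\beta_{\sigma|z}=\ft(\Sigma)$.
\end{prop}
\begin{proof}
Choose a polytope for $\Sigma$, and let $z_0$ be the point where the new ray meets the face $\sigma$. Move an additional point $z$ along a generic path near $z_0$, from the interior of the polytope to $(1+\varepsilon)z_0$. Let $G\colon|\Sigma|\to|\Sigma'|$ be the transport. We must show that $G\equiv\beta_{\sigma|z}$.

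A wall is crossed when $z$ passes through the hyperplane of a facet that contains $\sigma$. There the affine coordinates of $z$ are positive on $\sigma$. So each move has the form $(\sigma\rho|z\rho')$ or $(z\rho'|\sigma\rho)$. Write
$$\R^\sigma_{\geqslant0}=|\partial\sigma|\times\R_{\geqslant0}e_\sigma.$$
By (\ref{equ move}), each of these moves, and also $\beta_{\sigma|z}$, is the product of the identity of $|\partial\sigma|$ with a map of the remaining coordinates. All of them fix the points with $x_\sigma=x_z=0$.

Let $L$ be the link of $\sigma$. It follows that $G\circ\beta_{\sigma|z}^{-1}$ is supported on the ball $\partial\sigma*z*L$, where it equals $\id\times g$ for an automorphism $g$ of $|z*L|$ that fixes $|L|$. Embed this ball in the sphere $\partial\sigma*\partial(zz')*L$. Extending $g$ by the identity gives an element of $\Gamma_j^+$, where $j=n+1-\dim\sigma<n$. By (H) it lies in $E_j^+$, so $\id\times g$ is tame.
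\end{proof}

\begin{cor}\label{cor unimodular}
If $\Sigma$ is projective and unimodular, then $\ft(\Sigma)$ is the class of $r_\Sigma$.
\end{cor}
\begin{proof}
This holds for $\Sigma_{\mathbb P}$ by definition. By (\ref{equ blowup}) and Proposition \ref{prop stellar}, it holds for a projective fan if and only if it holds for a blow-up. We conclude by (\ref{par toric})(2).
\end{proof}

\subsection{Linear isotopies.}
\begin{para}\label{par L}
An \emph{arrangement} $\cA$ is a finite set of rational linear hyperplanes in $\R^n$. Its chambers are taken to be closed. Let $\cL(\cA)$ be the finite-dimensional space of orientation preserving homeomorphisms of $\R^n$ that are linear, with real coefficients, on each chamber. We write $\cL_n$ for the union of these spaces. A \emph{linear isotopy} is a path in some $\cL(\cA)$, and $\pi_0\cL_n$ is the set of linear isotopy classes.

We call a real simplicial fan $\Sigma$ \emph{adapted} to $f\in\cL_n$ if $f$ is linear on its cones, and both $\Sigma$ and $f(\Sigma)$ are projective. The two fans have the same simplicial complex, so we can define
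$$\rho(f,\Sigma)=\ft(f(\Sigma))\circ\ft(\Sigma)^{-1}\in\Gamma_n/E_n^+.$$
\end{para}

\begin{lemma}\label{lem adapted}
Every $f\in\cL(\cA)$ has an adapted fan that refines $\cA$. If $f\in\Gamma_n^+$, this fan can be chosen unimodular.
\end{lemma}
\begin{proof}
By (\ref{par toric})(1) there is a projective unimodular fan $\Sigma$ that refines $\cA$. Let $\ell_i$ be equations of the hyperplanes spanned by the walls of $f(\Sigma)$. For each $i$ in turn, subdivide every two-dimensional cone on which $\ell_i$ changes sign, at the ray where it vanishes. We obtain an iterated stellar subdivision $\Theta$ of $f(\Sigma)$ on whose cones no $\ell_i$ changes sign. If $f\in\Gamma_n^+$, we achieve the same with blow-ups by (\ref{par toric})(1).

There is a function, linear on the cones of $\Theta$, that is strictly convex inside each cone of $f(\Sigma)$. Adding a large multiple of $\sum|\ell_i|$ makes it strictly convex everywhere. So $\Theta$ is projective. The fan $f^{-1}(\Theta)$ is an iterated stellar subdivision of $\Sigma$, hence it is projective too.
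\end{proof}

\begin{lemma}\label{lem independent}
The class $\rho(f)=\rho(f,\Sigma)$ does not depend on the adapted fan $\Sigma$.
\end{lemma}
\begin{proof}
A stellar subdivision of an adapted fan is adapted, and gives the same class by Proposition \ref{prop stellar}. Given two adapted fans, we can cut the first along the walls of the second by stellar subdivisions, as in the previous proof. So it suffices to compare adapted fans $\Sigma'$ and $\Sigma$ such that $\Sigma'$ refines $\Sigma$.

We use the secondary fan of a set of generators of the rays of $\Sigma'$. Its chambers are the sets of height functions that induce a given projective simplicial fan, possibly with fewer rays. The fans of two adjacent chambers differ by a move $(\sigma|\tau)$, where the relative interiors of the cones $\sigma$ and $\tau$ meet in a ray (\cite[Chapters 4--5]{DRS}; see also \cite[\S15.3]{CLS}). Subdividing at this ray gives the same fan on both sides.

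Let $h$ be the heights given by a strictly convex function for $\Sigma$. For generic $\eta$ and small $\varepsilon>0$, the heights $h+\varepsilon\eta$ induce the fan $\Sigma_\eta$ obtained by subdividing each cone of $\Sigma$ according to $\eta$. The same construction, applied to a strictly convex function for $f(\Sigma)$, gives $f(\Sigma_\eta)$. Hence $\Sigma_\eta$ is adapted.

Both $\Sigma$ and $\Sigma'$ are of the form $\Sigma_\eta$. For the first, take $\eta$ to be zero on the old rays and positive on the new ones. For the second, take a strictly convex function for $\Sigma'$. A generic path of functions $\eta$ therefore joins $\Sigma$ to $\Sigma'$ through adapted fans, and consecutive ones have a common stellar subdivision.
\end{proof}

\begin{theorem}\label{thm isotopy}
Under the assumption \textup{(H)}, the inclusion $\Gamma_n^+\subset\cL_n$ induces a bijection $\Gamma_n^+/E_n^+\to\pi_0\cL_n$.
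\end{theorem}
\begin{proof}
A shear $s_1$ is joined to the identity by the maps $s_t(x)=x+tf(x)v$. For $\phi\in\Gamma_n^+$, the path $s_t\circ\phi$ is a linear isotopy. So the map is well defined, by Lemma \ref{lem shears}.

Let $f_t$ be a path in $\cL(\cA)$. For each $t_0$, choose a fan that refines $\cA$ and is adapted to $f_{t_0}$. Projectivity of a simplicial fan is an open condition, so this fan is adapted to $f_t$ for $t$ near $t_0$. By (\ref{par class}), $\rho(f_t)$ is locally constant, hence constant. On the other hand, for $\phi\in\Gamma_n^+$ we may use a unimodular adapted fan. Corollary \ref{cor unimodular} then shows that $\rho(\phi)$ is the class of $r_{\phi(\Sigma)}\circ r_\Sigma^{-1}=\phi$. This proves injectivity.

For surjectivity, let $f\in\cL_n$ be linear on a unimodular fan $\Sigma$. After a small linear isotopy, $f$ has rational coefficients. By (\ref{par toric})(3), a sequence of stellar subdivisions makes $f(\Sigma)$ unimodular. Suppose that the first one is at a vector $z$ in the relative interior of $f(\sigma)$. Blow up $\Sigma$ at $\sigma$, and move the image of the new generator along a straight segment to $z$. This is a linear isotopy. Repeating the operation, we reach a map that sends a unimodular fan onto a unimodular fan. Rescaling the images of the generators, we reach an element of $\Gamma_n^+$.
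\end{proof}

\section{Linear isotopies and diffeomorphisms}\label{sec smoothing}

In this section we do not assume (H). We use the following theorem: the inclusion $\mathrm{SO}(j)\subset\Diff^+(S^{j-1})$ is a weak homotopy equivalence for $j\leqslant4$. It is elementary for $j\leqslant2$. It is due to Smale \cite{Sma} for $j=3$, and to Cerf \cite{Cer} (on components) and Hatcher \cite{Hat} for $j=4$.

\subsection{Piecewise smooth maps.}
\begin{para}
For an arrangement $\cA$ in $\R^m$, consider the continuous maps $f\colon\R^m\to\R^m$ that are positively homogeneous of degree one and, away from the origin, smooth with positive Jacobian on each closed chamber. By Euler's relation $f(x)\neq0$ for $x\neq0$, so $f$ is proper. Let $\cD(\cA)$ be the space of such maps of topological degree one, with the $C^\infty$ topology on the intersections of the chambers with the unit sphere. The topological degree is constant in families, so in a deformation we only have to check the Jacobians.

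We write $\cD_m$ for the union of the $\cD(\cA)$. Families and homotopies in $\cD_m$ or $\cL_m$ are always required to lie in a single $\cD(\cA)$ or $\cL(\cA)$. In other words, homotopy groups are direct limits over $\cA$. The space $\cS_m=\cD(\emptyset)$ is the product of $\Diff^+(S^{m-1})$ with the contractible space of positive smooth functions on the sphere.
\end{para}

\begin{para}\label{par tangent}
The \emph{tangent map} of $f\in\cD(\cA)$ at $x\neq0$ is
$$v\longmapsto\lim_{t\to0^+}\frac{f(x+tv)-f(x)}{t}.$$
It is piecewise linear with positive determinants, so it is proper and has positive degree. It follows that $x$ is isolated in its fiber, and that this degree is the local degree of $f$ at $x$. The local degrees in a fiber add up to one. Hence $f$ is a homeomorphism, and its tangent maps have degree one. By the same argument they are homeomorphisms, so they lie in $\cL_m$.
\end{para}

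\begin{lemma}\label{lem secant}
The inclusion $\cL_m\subset\cD_m$ is a weak homotopy equivalence.
\end{lemma}
\begin{proof}
Consider a compact family in $\cD(\cA)$. Choose a rational simplicial fan that refines $\cA$, and take the $r$-th edgewise subdivision of the simplices spanned by its generators. The resulting simplices have finitely many shapes, and their diameters tend to zero as $r$ grows.

Let $I_rf$ be the map that agrees with $f$ at the vertices and is linear on the cones over these simplices. On these cones $D(I_rf)-Df$ tends to zero uniformly in the family. For large $r$, the straight homotopy from $f$ to $I_rf$ therefore has positive Jacobians. It is stationary when $f\in\cL(\cA)$.
\end{proof}

\subsection{Smoothing in low dimensions.}
\begin{para}
For a rational subspace $W\subseteq\R^m$, we denote by $\cA_W$ the set of hyperplanes of $\cA$ that contain $W$. We write $\cL_W$ for the union of the spaces $\cL(\cA_W)$.
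\end{para}

\begin{lemma}\label{lem LW}
Let $W$ have codimension $j$. If $\GL_j^+(\R)\subset\cL_j$ is a weak homotopy equivalence, then so is $\GL_m^+(\R)\subset\cL_W$.
\end{lemma}
\begin{proof}
We may assume $j>0$. Consider a family $T$ in $\cL_W$ over a disc, linear over the boundary. The restrictions $T|_W$ are linear injections. As the disc is contractible, we can write $T=gT'$, with $g$ a family in $\GL_m^+(\R)$ and $T'|_W=\id$. With respect to a rational complement of $W$, we have $T'(w,y)=(w+u(y),\bar T(y))$ with $\bar T\in\cL_j$. Scale $u$ to zero, and then deform $\bar T$ into $\GL_j^+(\R)$. Over the boundary the maps stay linear.
\end{proof}

\begin{theorem}\label{thm smoothing}
For $m\leqslant5$, the inclusion $\cS_m\subset\cD_m$ is a weak homotopy equivalence.
\end{theorem}
\begin{proof}
We argue by induction on $m$, starting from $\cS_1=\cD_1$. For $j<m$ we have $j\leqslant4$. The induction hypothesis, Lemma \ref{lem secant} and the theorems of Smale and Hatcher show that $\GL_j^+(\R)\subset\cL_j$ is a weak homotopy equivalence. So Lemma \ref{lem LW} applies to every $W\neq0$.

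Let $(f_p)_{p\in P}$ be a family in $\cD(\cA)$ over a disc $P$, possibly a point, with $f_p\in\cS_m$ for $p\in\partial P$. We deform it into $\cS_m$, keeping it in $\cS_m$ over $\partial P$.

\emph{Step 1: the singular strata.} Call $H\in\cA$ \emph{active} at $x\neq0$ if every neighborhood of $x$ contains a point of $H$, on no other hyperplane of $\cA$, at which some $f_p$ is not smooth. Across an inactive hyperplane all derivatives match near $x$. So near $x$ the maps $f_p$ are smooth on the chambers cut out by the active hyperplanes.

Let $W(x)\ni x$ be the intersection of the active hyperplanes, or $\R^m$ if there are none. It does not change when $\cA$ is enlarged. We have $W(x')\supseteq W(x)$ for $x'$ near $x$. If $W(x)=\R^m$ for all $x$, we are done.

Otherwise, let $F$ be a subspace of minimal dimension among the $W(x)$. The cone $Z=\{x:W(x)=F\}$ lies in $F$ and is closed in $\R^m\setminus\{0\}$. It is contained in the open cone $U=\{x:W(x)\supseteq F\}$. We will modify the family on a closed subcone of $U$ that contains $Z$, so that afterwards $W(x)\supsetneq F$ on that subcone. Finitely many such operations prove the theorem.

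Choose a smooth function $\chi$ on the unit sphere of $F$, with values in $[0,1]$, that is supported in $U$ and equal to $1$ near $Z$. Choose in this sphere a compact triangulable neighborhood $B\subset U$ of the support of $\chi$. Let $C$ be the intersection of the supports of $\chi$ and $1-\chi$. As $C$ is compact and disjoint from $Z$, there is $\delta>0$ such that for every $b\in C$
$$W'(b):=\bigcap_{b'\in B,\ |b'-b|<\delta}W(b')\ \supsetneq\ F.$$

\emph{Step 2: deforming the tangent maps.} For $b\in B$, let $T_{p,b}\in\cL_{W(b)}$ be the tangent map of $f_p$ at $b$. We construct an arrangement $\cA'\supseteq\cA$ and a homotopy $T_{p,b,s}\in\cL(\cA'_F)$, for $s\in[0,1]$. It will be smooth in $(b,s)$, with derivatives continuous in $p$, and have the following properties.
\begin{enumerate}
\item[(i)] $T_{p,b,0}=T_{p,b}$, and $T_{p,b,s}|_F$ does not depend on $s$.
\item[(ii)] $T_{p,b,s}$ is linear if $s=1$ or $p\in\partial P$.
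\item[(iii)] If $b\in C$, then $T_{p,b',s}\in\cL_{W'(b)}$ for all $b'$ near $b$.
\end{enumerate}

Triangulate $B$ with mesh less than $\delta/3$. For a simplex $\Delta$, put $W_\Delta=\bigcap_{b\in\Delta}W(b)\supseteq F$. The tangent maps over $P\times\Delta$ lie in $\cL_{W_\Delta}$, and this space contains the corresponding spaces of the faces of $\Delta$. We apply Lemma \ref{lem LW} to the cells $P\times\Delta$ in order of increasing dimension. This gives a continuous homotopy that satisfies (ii) and stays in $\cL_{W_\Delta}$ over $P\times\Delta$.

Restriction to $F$ is a fibration from $\GL_m^+(\R)$ to the space of linear injections of $F$ in $\R^m$. So we obtain (i) by multiplying on the left with a suitable homotopy in $\GL_m^+(\R)$. We also make the homotopy stationary near $s=0$ and near $s=1$.

To make it smooth, leave it unchanged on $F$ and replace it on $F^\perp$ by
$$\zeta(s)\,T_{p,b}+(1-\zeta(s))\sum_i\pi_i(b,s)\,T_{p,b_i,s_i}.$$
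Here $\zeta$ is a cut-off function, equal to $1$ near $0$ and supported in the initial stationary interval. The $\pi_i$ form a smooth partition of unity, and $(b_i,s_i)$ lies in the support of $\pi_i$. If these supports are small enough, the result is close to the given homotopy, so it lies in $\cL(\cA'_F)$. It satisfies (i) and (ii), and it satisfies (iii) once the supports have diameter less than $\delta/3$.

\emph{Step 3: deforming the maps.} Write $x=b+y$ with $b\in F$ and $y\in F^\perp$. We extend $\chi$ and $T$ to be invariant under scaling of $b$. Put
$$R_p(b+y)=f_p(b+y)-f_p(b)-T_{p,b}(y).$$
For small $\varepsilon>0$, choose a smooth function $\psi\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$, vanishes on $[\varepsilon,\infty)$, and satisfies $|r\psi'(r)|\leqslant\varepsilon$. With $\lambda=s\,\chi(b)\,\psi(|y|/|b|)$, we define
$$f_{p,s}(b+y)=f_p(b+y)+T_{p,b,\lambda}(y)-T_{p,b}(y)-\lambda R_p(b+y).$$
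This differs from $f_p$ only on the cone where $b\in\operatorname{supp}\chi$ and $|y|\leqslant\varepsilon|b|$. For small $\varepsilon$, this cone lies in $U$.

We estimate the derivative on a chamber of $\cA'_F$, for $|b|=1$ and $0<|y|\leqslant\varepsilon$. We have $R_p=O(|y|^2)$, $DR_p=O(|y|)$ and $|y|\,|D\lambda|=O(\varepsilon)$, with constants independent of $\varepsilon$. Also $Df_p=T_{p,b}+O(\varepsilon)$. Using (i), we get
$$Df_{p,s}=T_{p,b,\lambda}+O(\varepsilon).$$
The linear pieces of the maps $T_{p,b,\lambda}$ form a compact subset of $\GL_m^+(\R)$. So for small $\varepsilon$ we have $f_{p,s}\in\cD(\cA')$. By (ii), $f_{p,s}\in\cS_m$ when $p\in\partial P$.

It remains to examine the family $(f_{p,1})$ at a point $x=b+y$ of the modified cone. Every hyperplane that is active at $x$ contains both $F$ and $x$. If $y\neq0$, the new $W(x)$ is therefore larger than $F$. If $y=0$ and $b\in C$, it contains $W'(b)$ by (iii). If $y=0$ and $\chi=1$ near $b$, then near $x$ we have
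$$f_{p,1}(b'+y')=f_p(b')+T_{p,b',1}(y'),$$
which is smooth by (ii). In all cases $W(x)\supsetneq F$, as required.
\end{proof}

\section{Proofs of the main theorems and applications}\label{sec proofs}

\subsection{Generation by mutations.}

\begin{proof}[Proof of Theorems \ref{thm main} and \ref{thm five}]
We argue by induction on $n$, for $2\leqslant n\leqslant5$. The assumption (H) holds for $n=2$. Suppose that it holds for $n$. Then $E_n^+$ is normal by Proposition \ref{prop normal}. Theorem \ref{thm isotopy}, Lemma \ref{lem secant} and Theorem \ref{thm smoothing} give bijections
$$\Gamma_n^+/E_n^+\xrightarrow{\ \sim\ }\pi_0\cL_n\xrightarrow{\ \sim\ }\pi_0\cD_n\xleftarrow{\ \sim\ }\pi_0\cS_n=\pi_0\Diff^+(S^{n-1}).$$

The composite is a homomorphism. Indeed, write $\sim$ for equality in $\pi_0\cD_n$. This relation is preserved by precomposition with $\Gamma_n^+$ and by postcomposition with $\cS_n$. So if $\phi\sim g$ and $\phi'\sim g'$, with $\phi,\phi'\in\Gamma_n^+$ and $g,g'\in\cS_n$, then $\phi\phi'\sim g\phi'\sim gg'$. This proves Theorem \ref{thm five} for $n$.

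If $n\leqslant4$, the group $\Diff^+(S^{n-1})$ is connected. Hence $\Gamma_n=E_n$, and (H) holds for $n+1$. The remaining assertions of Theorem \ref{thm main} follow from (\ref{par trop}) and the finite generation of $\GL_n(\Z)$.
\end{proof}

\subsection{Dual complexes.}

\begin{proof}[Proof of Corollary \ref{cor dual}]
Let $K$ be the dual complex of $D$, and let $n=\dim X$. The cone $|K|$ parametrizes the valuations that are monomial with respect to $D$. Its primitive lattice points are the log canonical places of $(X,D)$. Fix a volume preserving map $X\dashrightarrow T$. Evaluating valuations on $z_1,\ldots,z_n$ gives a map $|K|\to\R^n$ with integral PL coordinates. As in (\ref{par trop}), it is bijective on lattice points, so it is an integral isomorphism.

The same applies to $(X',D')$. An isomorphism of dual complexes thus defines an element of $\Gamma_n$. By Theorem \ref{thm main} it equals $\trop(F)$ for some $F\in\Bir(T,\Omega)$. The corresponding map $X\dashrightarrow X'$ sends the valuation of each component of $D$ to the valuation of the corresponding component of $D'$.
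\end{proof}

\subsection{Remarks on higher dimensions.}
\begin{para}
The group $\pi_0\Diff^+(S^4)$ is abelian, since any two of its classes have representatives with disjoint supports. By Theorem \ref{thm five}, the commutator subgroup of $\Gamma_5^+$ therefore lies in $E_5$, and so in the image of $\trop$.
\end{para}

\begin{cor}\label{cor higher}
If $\Gamma_n=E_n$ for some $n\geqslant5$, then $\Diff^+(S^4)$ is connected.
\end{cor}
\begin{proof}
By Theorem \ref{thm five}, it suffices to show that $\Gamma_n=E_n$ implies $\Gamma_{n-1}=E_{n-1}$. The tangent map of $\phi\in\Gamma_n$ at a primitive vector $v$ induces a map
$$\phi_v\colon\R^n/\R v\longrightarrow\R^n/\R\phi(v).$$
After choosing integral bases, we regard it as an element of $\Gamma_{n-1}$. If $\phi$ is linear or equal to $\mu^{\pm1}$, then $\phi_v$ is a linear map composed with a shear. By the chain rule, $\phi_v\in E_{n-1}$ for every $\phi\in E_n$. Finally, every $\phi'\in\Gamma_{n-1}$ equals $(\phi'\times\id)_{e_n}$.
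\end{proof}

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[Bla]{Bla} J. Blanc, \emph{Symplectic birational transformations of the plane}, Osaka J. Math. \textbf{50} (2013).

\bibitem[BM]{BM} M. Brown and E. Mazzon, \emph{The essential skeleton of a product of degenerations}, Compos. Math. \textbf{155} (2019).

\bibitem[CFP]{CFP} J. Cannon, W. Floyd and W. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. \textbf{42} (1996).

\bibitem[Cer]{Cer} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois}, Lecture Notes in Math. \textbf{53}, Springer, 1968.

\bibitem[CLS]{CLS} D. Cox, J. Little and H. Schenck, \emph{Toric varieties}, Amer. Math. Soc., 2011.

\bibitem[DP]{DP} C. De Concini and C. Procesi, \emph{Complete symmetric varieties II. Intersection theory}, Adv. Stud. Pure Math. \textbf{6} (1985).

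\bibitem[DRS]{DRS} J. De Loera, J. Rambau and F. Santos, \emph{Triangulations: structures for algorithms and applications}, Springer, 2010.

\bibitem[Eps]{Eps} D. B. A. Epstein, \emph{The simplicity of certain groups of homeomorphisms}, Compos. Math. \textbf{22} (1970).

\bibitem[Ewa]{Ewa} G. Ewald, \emph{\"Uber stellare \"Aquivalenz konvexer Polytope}, Resultate Math. \textbf{1} (1978).

\bibitem[Gai]{Gai} A. Gaifullin, \emph{Local formulae for combinatorial Pontryagin classes}, Izv. Math. \textbf{68} (2004).

\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov and A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[Hat]{Hat} A. Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq\mathrm{O}(4)$}, Ann. of Math. \textbf{117} (1983).

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, in: The unity of mathematics, Progr. Math. \textbf{244}, Birkh\"auser, 2006.

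\bibitem[Kui]{Kui} N. Kuiper, \emph{On the smoothings of triangulated and combinatorial manifolds}, in: Differential and combinatorial topology, Princeton Univ. Press, 1965.

\bibitem[Lan]{Lan} C. Lange, \emph{Equivariant smoothing of piecewise linear manifolds}, arXiv:1507.02395.

\bibitem[Lic]{Lic} W. B. R. Lickorish, \emph{Simplicial moves on complexes and manifolds}, Geom. Topol. Monogr. \textbf{2} (1999).

\bibitem[LZ]{LZ} K. Loginov and Z. Zhang, \emph{Birational invariants of volume preserving maps}, preprint, 2024.

\bibitem[MMS]{MMS} M. Mauri, E. Mazzon and M. Stevenson, \emph{On the geometric $P=W$ conjecture}, Selecta Math. \textbf{28} (2022).

\bibitem[Mor]{Mor} R. Morelli, \emph{The birational geometry of toric varieties}, J. Algebraic Geom. \textbf{5} (1996).

\bibitem[Mun]{Mun} J. Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960).

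\bibitem[MN]{MN} M. Musta\c{t}\u{a} and J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. \textbf{2} (2015).

\bibitem[RS]{RS} C. Rourke and B. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Sma]{Sma} S. Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959).

\bibitem[Usn]{Usn} A. Usnich, \emph{Symplectic automorphisms of $\mathbb{CP}^2$ and the Thompson group $T$}, arXiv:math/0611604.

\bibitem[W{\l}o]{Wlo} J. W{\l}odarczyk, \emph{Decomposition of birational toric maps in blow-ups and blow-downs}, Trans. Amer. Math. Soc. \textbf{349} (1997).

\end{thebibliography}

\end{document}
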